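\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Deterministic Quasi-Polynomial Counting of Matchings in All Graphs\\ and a Generalization to Stable Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The number of matchings of a graph has had a polynomial time randomized approximation scheme since 1989. On graphs of unbounded degree, deterministic schemes have needed time exponential in $\sqrt n$. We give a deterministic algorithm that approximates the number of matchings of every $n$-vertex graph within a factor $1+\eps$ in time $n^{O(\log^2(n/\eps))}$.

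We then prove a counterpart for real stable polynomials with nonnegative coefficients, given by an evaluation oracle. If the roots on the coordinate axes stay away from the origin, the sum of all square-free coefficients has a deterministic quasi-polynomial approximation scheme. Applications include matchings of a prescribed size and determinantal point processes under partition constraints.
\end{abstract}

\section{Introduction}
Many counting problems ask for the pairing $q(\partial z)p(z)|_{z=0}$ of two polynomials with nonnegative coefficients. Extending Gurvits's permanent inequality \cite{Gur06}, Anari and Oveis Gharan \cite{AO17} showed that a convex program estimates this pairing within a factor $e^{\min\{\deg p,\deg q\}}$ when $p$ and $q$ are real stable. We ask when a deterministic algorithm can replace the exponential factor by $1+\eps$.

Write $C_p(S)$ for the coefficient of $\prod_{i\in S}z_i$ in $p\in\R[z_1,\dots,z_n]$. The pairing that we study is
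\[
M_p(s)=\prod_{i=1}^n(1+s\,\partial_{z_i})\,p(z)\Big|_{z=0}=\sum_{S\subseteq[n]}s^{|S|}C_p(S).
\]
Two examples explain the choice.

\paragraph{Matchings:} Let $A$ be the weighted adjacency matrix of a simple graph, and define
\[
M_A(s)=\sum_{F\text{ a matching}}s^{|F|}\prod_{uv\in F}A_{uv}.
\]
This is the monomer-dimer partition function. With unit weights, $M_A(1)$ is the number of matchings. For a bipartite graph, $M_A=M_p$ with $p=\prod_{u}(1+\sum_iA_{ui}z_i)$, where $u$ and $i$ range over the two sides.

\paragraph{Constrained determinantal processes:} Let $L$ be a positive semidefinite matrix whose indices are partitioned into $P_1,\dots,P_n$. Let $D(z)$ be the diagonal matrix equal to $z_i$ on $P_i$, and let $p=\det(I+D(z)L)$. Then $M_p(1)$ is the sum of $\det L_{S,S}$ over the sets $S$ that meet each part at most once.

\medskip
Randomized algorithms for such problems are well developed. Jerrum and Sinclair \cite{JS89} gave a fully polynomial scheme for matchings in all graphs. Schemes for the permanent \cite{JSV04} and for common bases of two matroids \cite{CL26,Ope26} followed.

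Deterministic algorithms lag behind even on the first of these problems. Bayati, Gamarnik, Katz, Nair and Tetali \cite{BGKNT07} count matchings in time $(n/\eps)^{O(\sqrt\Delta\log\Delta)}$, where $\Delta$ is the maximum degree. For general graphs and fixed $\eps$, this is $\exp(O(\sqrt n\log^2n))$. The factor $\sqrt\Delta$ is the true correlation length on a regular tree. It also appears in the interpolation method \cite{PR17,Bar18} and in the algorithm of Kudria, Luo and Majid \cite{KLM26}. Miao and Yin \cite{MY26} recently listed deterministic counting of matchings without a degree bound as an open problem.

\subsection{Our Contributions}
Our main theorem removes the degree from the exponent. Throughout, $n\ge2$, $0<\eps\le1/2$ and $\lambda\ge1$. Inputs and oracle answers are rational, and running times omit a factor polynomial in their bit length.

\begin{theorem}\label{thm:match}
Given a graph on $n$ vertices with edge weights $A_{uv}\in[0,\lambda]$, a deterministic algorithm approximates $M_A(1)$ within a factor $1+\eps$ in time
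\[
n^{O(\lambda\log^2(n/\eps))}.
\]
\end{theorem}

To our knowledge, no deterministic scheme with running time $\exp(n^{o(1)})$ was known for all graphs, even with unit weights. The next theorem extends the bipartite case to stable polynomials, at the price of a larger power of the logarithm.

\begin{theorem}\label{thm:stable}
Let $p\in\R[z_1,\dots,z_n]$ be real stable with nonnegative coefficients, and let $N=n+\deg p$. Suppose that none of the univariate polynomials $s\mapsto p(s\be_i)$ has a root in $(-1/\lambda,0]$. Given an evaluation oracle for $p$, a deterministic algorithm approximates $M_p(1)$ within a factor $1+\eps$ in time $N^{O(\lambda\log^7(N/\eps))}$.
\end{theorem}

The hypothesis concerns one variable at a time. It allows $M_p$ to have roots at distance $N^{-\Omega(1)}$ from the origin, in which case interpolation from the origin uses $N^{\Omega(1)}$ coefficients. We derive two further consequences.

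\begin{corollary}\label{cor:size}
Let $\nu$ be the size of a maximum matching of an $n$-vertex graph, let $0<\delta<1/2$, and let $k\le(1/2-\delta)\nu$. The number of matchings with exactly $k$ edges can be approximated deterministically within a factor $1+\eps$ in time $n^{O(\log^4(n/\eps)/\delta)}$.
\end{corollary}

\begin{corollary}\label{cor:dpp}
Let $L\in\R^{N\times N}$ be positive semidefinite. Let $P_1,\dots,P_n$ be a partition of $[N]$ such that each block $L_{P_i,P_i}$ has operator norm at most $\lambda$. Then
\[
\sum_{S:\ |S\cap P_i|\le1\ \forall i}\det L_{S,S}
\]
can be approximated deterministically within a factor $1+\eps$ in time $N^{O(\lambda\log^7(N/\eps))}$.
\end{corollary}

These running times are not polynomial, so the polynomial time question of \cite{MY26} remains open. Our results also give no approximation scheme for the permanent. There, recent deterministic polynomial time algorithms achieve the factors $(1+\eps)^n$ \cite{DJ26} and $e^{o(n)}$ \cite{KLM26}, and Yi \cite{Yi26} obtains relative error for a class of dense matrices. In a related direction, Yin and Zhang \cite{YZ26} give fully polynomial schemes for several spin systems of unbounded degree, improving on costs of the form $(n/\eps)^{O(\log\Delta)}$. The obstacle addressed here is the additional factor $\sqrt\Delta$ in the exponent.

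\paragraph{Techniques.}
The exact recursion for matchings turns out to be the mean-field equation evaluated at shifted vertex weights. The shift is a single directional derivative of the logarithm of a function with positive real part. The Schwarz lemma therefore bounds it independently of the degree. Iterating $j$ times gives error $O(n2^{-j})$ for $\log M_A(s)$ at $s$ of order $1/j$. Analytic continuation to $s=1$ keeps an accuracy of about $e^{-\Omega(\sqrt j)}$, which is enough. For Theorem~\ref{thm:stable}, we apply the operators $1+\partial_{z_i}$ one at a time and store only a Taylor polynomial of the logarithm, about a moving center. The Schwarz lemma now limits the growth of truncation errors.

Several ingredients come from earlier work. The mean-field equation is the quadratic vector equation of random matrix theory \cite{HRS07,AEK19}, and absorbing an error into its argument is analogous to approximate subordination \cite{Kar15}. Stopping an iteration that loses derivatives at an exponentially small error is a classical device \cite{Nei84}. The continuation step is a variant of Barvinok's method \cite{Bar18}. Lemma~\ref{lem:step} is a form of the barrier argument of Marcus, Spielman and Srivastava \cite{MSS15}. Lemma~\ref{lem:batches} transfers the estimator of Wigderson and Xiao \cite{WX08} to hyperbolic polynomials; see \cite{SZ22} for related concentration bounds.

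\paragraph{Structure of the paper.}
Section~\ref{sec:prelim} collects background and proves the continuation lemma. Section~\ref{sec:app} derives all the results above from two propositions about small $s$. Sections~\ref{sec:match} and~\ref{sec:stable} prove these propositions and are independent of each other.

\section{Preliminaries}\label{sec:prelim}
We write $\HH=\{z\in\C:\re z>0\}$ for the right half-plane, $\be_i$ for the standard basis vectors, and $\partial_w$ for the derivative in direction $w$. We abbreviate $\partial_{\be_i}$ to $\partial_i$. Reciprocals and logarithms of vectors are taken coordinatewise.

\subsection{Holomorphic Maps}
\begin{fact}[Schwarz--Pick]\label{fact:pick}
If $f$ is a holomorphic map from the disc $|s|<\rho$ to $\HH$, then $|f'(s)|\le 2\rho\re f(s)/(\rho^2-|s|^2)$. In particular, $|(\log f)'(0)|\le2/\rho$.
\end{fact}

\begin{fact}[Earle--Hamilton \cite{EH70}]\label{fact:eh}
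A holomorphic map from $\HH^n$ into a compact subset of $\HH^n$ has a unique fixed point, and its iterates converge to that point.
\end{fact}

\subsection{Stable Polynomials}
A real polynomial is \emph{real stable} if it does not vanish when all variables have positive imaginary part. On that region $\im(\partial_ip/p)\le0$. Real stability is preserved by products, by the operators $1+\partial_i$, and by real substitutions that leave a nonzero polynomial. If $A_1,\dots,A_n$ are positive semidefinite, then $\det(I+\sum_iz_iA_i)$ is real stable.

\begin{fact}[{\cite[Theorem 4.5]{BBL09}}]\label{fact:hom}
If $p$ is real stable with nonnegative coefficients and $d\ge\deg p$, then $P(y_0,\dots,y_n)=y_0^d\,p(y_1/y_0,\dots,y_n/y_0)$ is real stable.
\end{fact}

\begin{fact}[G{\aa}rding \cite{Gar59}]\label{fact:garding}
For such a $P$, let $K$ be the component of $\{P\ne0\}\subseteq\R^{n+1}$ containing the positive orthant. Then $K$ is an open convex cone, and $P$ has no zeros on $K+i\R^{n+1}$. For $c\in K$ and real $y$, the roots of $s\mapsto P(sc-y)$ are real. They are all nonnegative exactly when $y\in\overline K$.
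\end{fact}

\begin{fact}[Helton--Vinnikov \cite{HV07,LPR05}]\label{fact:hv}
If $c\in K$ and $P(c)=1$, then for all real vectors $y,v$ there are real symmetric $d\times d$ matrices $Y,V$ such that $P(sc-ay-bv)=\det(sI-aY-bV)$ for all $s,a,b$.
\end{fact}

\subsection{Continuation of Real-Rooted Polynomials}
\begin{lemma}\label{lem:cont}
Let $M(s)=\prod_{i=1}^n(1+a_is)$ with all $a_i\ge0$, and put $f(T)=\log M(T^{-2})$ for $T\in\HH$. Fix positive integers $T_0$ and $L$. Suppose that $f$ is known within $2n\,2^{-16L}$ at $2L+1$ prescribed rational points of $[T_0,2T_0]$. Then for any $T\in\HH$ with $|T|\le T_0$ we can estimate $f(T)$ in polynomial time, with error at most
\[
\frac{8n}{\gamma}\,e^{-\gamma L},\qquad\text{where }\gamma=\frac{\re T}{2T_0}.
\]
\end{lemma}
\begin{proof}
Substitute $w=(T-T_0)/(T+T_0)$. For $a\ge0$,
\[
1+\frac a{T^2}=\Big(1+\frac a{T_0^2}\Big)\frac{(1+\zeta w)(1+\bar\zeta w)}{(1+w)^2},\qquad\zeta=\frac{T_0-i\sqrt a}{T_0+i\sqrt a}.
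\]
Since $|\zeta|=1$, we get $f=\sum_lf_lw^l$ with $|f_l|\le4n$ for $l\ge1$.

Take $2L+1$ equally spaced nodes from $w=0$ to $w=2^{-8}$, and let $Q=\sum_lQ_lw^l$ interpolate the given values. At the nodes, $Q$ differs from $\sum_{l\le2L}f_lw^l$ by at most $3n2^{-16L}$. For $|w|\le2^{-8}$, the absolute values of the Lagrange basis polynomials sum to at most $(8L)^{2L}/(2L)!\le(4e)^{2L}\le2^{7L}$. Cauchy's estimate gives $|Q_l-f_l|\le3n2^{8l-9L}$ for $l\le 2L$, and hence $\sum_{l\le L}|Q_l-f_l|\le4n2^{-L}$.

Output $\sum_{l\le L}Q_lw^l$. At the target, $1-|w|^2=4T_0\re T/|T+T_0|^2\ge2\gamma$, so $|w|\le1-\gamma$. The omitted tail is at most $4ne^{-\gamma L}/\gamma$. The bound follows because $\gamma\le1/2$.
\end{proof}

The lemma applies to $M_A$ by the theorem of Heilmann and Lieb \cite{HL72}. It also applies to $M_p$ when $p$ is as in Fact~\ref{fact:hom} and $p(0)=1$. Indeed, $y_0^dM_p(1/y_0)$ is obtained from $\prod_{i\ge1}(1+\partial_i)P$ by setting $y_1=\dots=y_n=0$, so it is real-rooted, and its coefficients are nonnegative.

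\section{Applications in Counting}\label{sec:app}
The following two propositions are the technical core of the paper. Both algorithms are deterministic.

\begin{proposition}\label{prop:match}
Suppose that $A$ has entries in $[0,1]$. Let $1\le j\le n$, and let $T\ge6\sqrt j$ be rational. Then $\log M_A(T^{-2})$ can be computed within $2n2^{-j}$ in time $n^{O(j)}$.
\end{proposition}

\begin{proposition}\label{prop:stable}
There is an absolute constant $C_0$ with the following property. Let $p$ satisfy the hypotheses of Theorem~\ref{thm:stable} with $\lambda=1$ and $p(0)=1$. Put $d=\deg p+n+1$ and $\Lambda=\lceil\log(nd)\rceil+3$. If $\Lambda\le j\le n$ and $U\ge C_0j\Lambda^5$ is rational, then $\log M_p(1/U)$ can be computed within $2\cdot2^{-j}$ in time $d^{O(j)}$.
\end{proposition}

In the proofs below, we may assume that $j$, $\lambda$ and $1/\delta$ are at most $n$. Otherwise exact computation, in time $2^{O(n)}$ for graphs and $N^{O(n)}$ for polynomials, meets the stated bound. We also round $\lambda$ up to a perfect square. The letter $C$ denotes a sufficiently large constant.

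\begin{proof}[Proof of Theorem~\ref{thm:match}]
Apply Lemma~\ref{lem:cont} to $M_{A/\lambda}$ with target $T=\lambda^{-1/2}$. Choose $L=\ell^2$, $j=16L$ and $T_0=24\ell=6\sqrt j$. Proposition~\ref{prop:match} supplies the required values. We have $\gamma L=\ell/(48\sqrt\lambda)$ and $1/\gamma\le n^{O(1)}$. So $\ell=\lceil C\sqrt\lambda\log(n/\eps)\rceil$ gives $\log M_A(1)$ within $\eps/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Replace $p$ by $p(z/\lambda)/p(0)$, and again use the target $T=\lambda^{-1/2}$. Choose $j=16L$ and $T_0=\lceil(C_0j\Lambda^5)^{1/2}\rceil$. Proposition~\ref{prop:stable} supplies the values for Lemma~\ref{lem:cont}. Now $\gamma L=\Omega(\sqrt{L/(\lambda\Lambda^5)})$, so $L=\lceil C\lambda\Lambda^5\log^2(N/\eps)\rceil$ suffices.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dpp}]
Write $L$ as the Gram matrix of vectors $v_a$, and put $A_i=\sum_{a\in P_i}v_av_a^{\mathsf T}$. Then $p=\det(I+D(z)L)=\det(I+\sum_iz_iA_i)$ is real stable. Since $\|A_i\|=\|L_{P_i,P_i}\|\le\lambda$, Theorem~\ref{thm:stable} applies.
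\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:size}]
Assume $k\ge1$. Draw a matching $F$ with probability proportional to $s^{|F|}$. By real-rootedness, $|F|$ is distributed as a sum of independent Bernoulli variables.

The two ends of an edge $uv$ are both unmatched with probability $\Pr[uv\in F]/s\le1/s$. Summing over a maximum matching gives $2\,\mathbb E|F|\ge(1-1/s)\nu$. Hence $\mathbb E|F|=k$ for some $s\in[n^{-2},1/\delta]$. An integer mean of a Bernoulli sum is a mode \cite{Dar64}, so $\Pr[|F|=k]\ge1/n$ at this $s$. Minimize $M_A(s)/s^k$, up to a constant factor, over a geometric grid of ratio $1+1/n$ in this interval. This finds an $s$ with $\Pr[|F|=k]=\Omega(1/n)$. It remains to estimate this probability within $O(e^{-H})$, where $H=C\log(n/\eps)$.

Let $\sigma^2$ be the variance of $|F|$, and let $\phi(\alpha)=M_A(se^{i\alpha})/M_A(s)$. The product formula for $\phi$ gives $|\phi(\alpha)|\le e^{-\sigma^2}$ for $\pi/2\le|\alpha|\le\pi$, and $|\phi(\pi/2)|\ge e^{-2\sigma^2}$. An estimate of $\log|\phi(\pi/2)|$ therefore certifies one of two cases.
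\begin{itemize}
\item If $\sigma^2\ge H$, use Fourier inversion at the $n$-th roots of unity and omit the angles $|\alpha|>\pi/2$.
\item If $\sigma^2\le3H$, Bernstein's inequality puts all but $e^{-H}$ of the mass in an interval of length $O(H)$, which must contain $k$. Use Fourier inversion at the $m$-th roots of unity, for an odd $m=O(H)$ larger than this length.
\end{itemize}
Every angle used has $|\alpha|\le\pi-\Omega(1/H)$. So $T=(se^{i\alpha})^{-1/2}$ satisfies $|T|\ge\sqrt\delta$ and $\re T=\Omega(|T|/H)$. Proposition~\ref{prop:match} and Lemma~\ref{lem:cont} give $f(T)$ within $e^{-H}$, with $\ell=O(H^2/\sqrt\delta)$, $L=\ell^2$ and $T_0=\max\{24\ell,\lceil|T|\rceil\}$.
\end{proof}

\section{The Matching Polynomial}\label{sec:match}
This section proves Proposition~\ref{prop:match}. Give each vertex $v$ of the graph $G$ a variable $t_v$, and define
\[
Z_G(t)=\sum_{F\text{ a matching}}\ \prod_{uv\in F}A_{uv}\prod_{v\text{ unmatched}}t_v,\qquad R_v=\frac{Z_{G-v}}{Z_G}=\partial_v\log Z_G.
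\]
Splitting on the partner of $v$ gives the recursion of \cite{HL72},
\begin{equation}\label{eq:hl}
\frac{Z_G}{Z_{G-v}}=t_v+\sum_{u\ne v}A_{uv}\frac{Z_{G-v-u}}{Z_{G-v}}.
\end{equation}
By induction on the number of vertices, $Z_G$ has no zeros on $\HH^n$, and $R$ maps $\HH^n$ to $\HH^n$.

Deleting the vertices one at a time writes $Z_G(T\bone)=T^nM_A(T^{-2})$ as a product of $n$ factors of the form $1/R_v(T\bone)$, each in an induced subgraph. It is therefore enough to compute $R(T\bone)$ within a factor $\exp(2^{-j})$ in each coordinate.

\subsection{An Exact Shift of the Mean-Field Equation}
The next lemma is known \cite{HRS07,AEK19}. We include its short proof.

\begin{lemma}\label{lem:mf}
For each $t\in\HH^n$, the equation $1/X=t+AX$ has a unique solution $X(t)\in\HH^n$. The map $t\mapsto X(t)$ is holomorphic.
\end{lemma}
\begin{proof}
The map $\Psi_t(Y)=1/(t+AY)$ sends $\HH^n$ into a bounded subset of $\HH^n$. So $\Psi_t\circ\Psi_t$ sends $\HH^n$ into a compact subset, and has a unique fixed point by Fact~\ref{fact:eh}. This point is then the unique fixed point of $\Psi_t$. The iterates started at $\bone$ are holomorphic and locally bounded in $t$, so their limit is holomorphic.
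\end{proof}

Let $D_v=\sum_uA_{uv}\partial_u$, and define the \emph{shift} $\omega$ by $\omega_v=D_v\log R_v$.

\begin{lemma}\label{lem:shift}
If $t$ and $t+\omega(t)$ lie in $\HH^n$, then $R(t)=X(t+\omega(t))$.
\end{lemma}
\begin{proof}
For $u\ne v$, we have
\[
\frac{Z_{G-v-u}}{Z_{G-v}}=\partial_u\log(Z_GR_v)=R_u+\partial_u\log R_v.
\]
Thus \eqref{eq:hl} reads $1/R=t+\omega+AR$. Now use the uniqueness in Lemma~\ref{lem:mf}.
\end{proof}

The direction of $D_v$ has $\ell_\infty$ norm at most $1$, whatever the degree of $v$. This is why the degree never appears in the estimates that follow.

\subsection{The Iteration}
Put $\omega^0=0$. For $i=0,\dots,j$, define
\begin{equation}\label{eq:iter}
Y^i(t)=X\big(t+\omega^i(t)+c^i\big),\qquad\omega^{i+1}_v=D_v\log Y^i_v.
\end{equation}
Here $c^i$ is any constant real vector with $\|c^i\|_\infty\le2^{-j}/T$. We will use it to keep all numbers rational.

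\begin{lemma}\label{lem:iter}
These functions are holomorphic near $T\bone$, and $\|\log Y^j(T\bone)-\log R(T\bone)\|_\infty\le2^{-j}$.
\end{lemma}
\begin{proof}
Let $\mathcal D$ be the closed polydisc of radius $T/2$ about $T\bone$. By Fact~\ref{fact:pick}, every holomorphic $f:\HH^n\to\HH$ satisfies
\begin{equation}\label{eq:lip}
|\partial_w\log f|\le\frac4T\|w\|_\infty\quad\text{on }\mathcal D.
\end{equation}
In particular, $\|\omega\|_\infty\le4/T$ on $\mathcal D$.

For $0\le i\le j$, let $\mathcal D_i$ be the closed polydisc of radius $(1-i/j)T/4$ about $T\bone$, and put $\eps_i=\sup_{\mathcal D_i}\|\omega^i-\omega\|_\infty$. Suppose that $\omega^i$ is holomorphic near $\mathcal D_i$ and that $\eps_i\le4/T$. Both conditions hold for $i=0$. Since $9/T\le T/4$, the points $t+\omega(t)$ and $t+\omega^i(t)+c^i$ lie in $\mathcal D$ for all $t\in\mathcal D_i$. So $Y^i$ is holomorphic near $\mathcal D_i$. Lemma~\ref{lem:shift} and \eqref{eq:lip}, applied to the coordinates of $X$, give
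\begin{equation}\label{eq:y}
\|\log Y^i-\log R\|_\infty\le\frac4T\Big(\eps_i+\frac{2^{-j}}T\Big)\quad\text{on }\mathcal D_i.
\end{equation}
Let $i<j$. About any point of $\mathcal D_{i+1}$, the disc of radius $T/(4j)$ in the direction of $D_v$ lies in $\mathcal D_i$. By Cauchy's estimate,
\[
\eps_{i+1}\le\frac{16j}{T^2}\Big(\eps_i+\frac{2^{-j}}T\Big)\le\frac12\Big(\eps_i+\frac{2^{-j}}T\Big).
\]
The induction continues and ends with $\eps_j\le5\cdot2^{-j}/T$. Since $T^2\ge36$, the claim follows from \eqref{eq:y}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:match}]
We maintain the exact Taylor polynomial of $\omega^i$ at $T\bone$ up to degree $j-i$. It has $n^{O(j)}$ coefficients.

First we choose $c^i$. Let $t^*=T\bone+\omega^i(T\bone)$, a real vector with entries at least $1$. In logarithmic coordinates, $Y\mapsto1/(t^*+AY)$ contracts the $\ell_\infty$ distance on $(0,1]^n$ by a factor $n/(n+1)$. So polynomially many rounded iterations give a rational $x>0$, of polynomial bit length, with $\|1/x-Ax-t^*\|_\infty\le2^{-j}/T$. Set $c^i=1/x-Ax-t^*$. Then $Y^i(T\bone)=x$ exactly.

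Next we find the other Taylor coefficients of $Y=Y^i$, degree by degree, from the equations $Y_v\cdot(t+\omega^i+c^i+AY)_v=1$. In the unknowns $Y_v/x_v$, each monomial gives a linear system with matrix $I+Q$, where $Q_{vu}=x_vA_{vu}x_u$. The matrix $Q$ is nonnegative with row sums $1-x_v(t^*_v+c^i_v)<1$, so $I+Q$ is invertible. Then \eqref{eq:iter} gives $\omega^{i+1}$ up to degree $j-i-1$.

Each new coefficient is a polynomial of degree $O(j)$ in $T$, the old coefficients, and the entries of $A$, $x$, $1/x$ and $(I+Q)^{-1}$. With common denominators, the $j$ rounds increase bit lengths by a factor of at most $j^{O(j)}\le n^{O(j)}$. By Lemma~\ref{lem:iter}, the last vector $x$ is the required estimate of $R(T\bone)$.
\end{proof}

\section{General Stable Polynomials}\label{sec:stable}
This section proves Proposition~\ref{prop:stable}. Let $\kappa>0$ be a sufficiently small rational constant. Constants in the $O(\cdot)$ estimates of errors and norms do not depend on $\kappa$. Set
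\[
r=\kappa/\Lambda,\qquad\theta=r^2,\qquad\eta=r^4/j,\qquad m=\lceil4/\eta\rceil.
\]
We choose $C_0$ so that $U\ge C_0j\Lambda^5$ implies $U\ge2\log(2md)/\eta$.

\subsection{The Tube and Its Norms}
Multiply $p$ by $\prod_i(1+\tau z_i)$, where $\tau=2^{-j}/n$. This preserves the hypotheses and changes $\log M_p(1/U)$ by at most $2^{-j}$. Homogenize the result to degree $d$, obtaining $P$. Let $K$ be its cone from Fact~\ref{fact:garding}, and let $\Omega=K+i\R^{n+1}$. Write $y\preceq y'$ if $y'-y\in\overline K$. Since $P(\be_0)=1$, we have $\be_0\in K$. The hypothesis on the roots says that
\[
0\preceq\be_i\preceq\be_0\qquad\text{for all }i.
\]

Define $P_k=(1+\partial_k)\cdots(1+\partial_1)P$, and put
\[
F_k=\log P_k,\qquad g_{i,k}=1+\partial_iF_k,\qquad h_k=1/g_{k,k-1}.
\]
Suppose that $P_k$ has no zeros on $\Omega$. For $z\in\Omega$, the roots of $s\mapsto P_k(z+s\be_i)$ then have negative real part, so $\re g_{i,k}(z)\ge1$. Hence $P_{k+1}=P_kg_{k+1,k}$ has no zeros on $\Omega$ either. By induction, all these functions are holomorphic on $\Omega$, each $h_k$ maps $\Omega$ to $\HH$ with $|h_k|\le1$, and
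\begin{equation}\label{eq:rec}
F_k=F_{k-1}+\log(1+\partial_kF_{k-1}).
\end{equation}
Our goal is to compute $F_n(U\be_0)=d\log U+\log M_p(1/U)$. The function $F_n$ does not depend on the order of the operators, which we are free to choose.

For $c\in K$ and $w\in\C^{n+1}$, define the Carath\'eodory norm
\[
|w|_c=\sup\big\{|\partial_wf(c)|/\re f(c)\ :\ f:\Omega\to\HH\text{ holomorphic}\big\}.
\]

\begin{lemma}\label{lem:norm}
Let $c,c'\in K$.
\begin{enumerate}
\item[(a)] If $\Psi:\Omega\to\Omega$ is holomorphic and $\Psi(c)=c'$, then $|D\Psi(c)w|_{c'}\le|w|_c$.
\item[(b)] If $|w|_c<1$, then $c+w\in\Omega$.
\item[(c)] If $v_k\succeq0$, $\sum_kv_k\preceq\alpha c$ and $|\zeta_k|\le1$, then $|\sum_k\zeta_kv_k|_c\le2\alpha$.
\item[(d)] If $f:\Omega\to\HH$ is holomorphic and $|w|_c\le1/2$, then $|\log f(c+w)-\log f(c)|\le3|w|_c$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), compose $f$ with $\Psi$. For (b), every real linear form $\ell$ that is positive on $K$ maps $\Omega$ to $\HH$. So $|\ell(w)|<\ell(c)$ for all such $\ell$, and $c+\re w\in K$. For (c), the point $c+s\sum_k\zeta_kv_k$ lies in $\Omega$ for $|s|<1/\alpha$, and Fact~\ref{fact:pick} applies. For (d), use (b) and integrate the bound of Fact~\ref{fact:pick} for $s\mapsto f(c+sw)$ over $[0,1]$.
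\end{proof}

In particular, $|\be_i|_c\le2/U$ whenever $c\succeq U\be_0$. The next lemma says that each operator acts on $g$ as a small translation.

\begin{lemma}\label{lem:step}
For $y\succeq U\be_0$ and all $i,k\in[n]$, there is an $s$ with $h_k(y)\le s\le(1+2/U)h_k(y)$ such that
\[
g_{i,k}(y)=g_{i,k-1}(y+s\be_k)\le g_{i,k-1}(y).
\]
\end{lemma}
\begin{proof}
Let $\varphi(s)=g_{i,k-1}(y+s\be_k)$ and $h=h_k(y)\in(0,1]$. Differentiating \eqref{eq:rec} gives $g_{i,k}(y)=\varphi(0)+h\varphi'(0)$.

Since $P_{k-1}$ is real stable, the real rational function $\varphi$ has $\im\varphi\le0$ on the upper half-plane. It is finite and at least $1$ for $s>-U$. Its partial fraction expansion is therefore
\[
\varphi(s)=a+\sum_\nu\frac{b_\nu}{s+\rho_\nu},\qquad b_\nu\ge0,\quad\rho_\nu\ge U.
\]
Now $1/\rho-h/\rho^2=1/(\rho+s)$ for $s=h/(1-h/\rho)$. So $\varphi(0)+h\varphi'(0)$ lies between $\varphi((1+2/U)h)$ and $\varphi(h)$. The lemma follows because $\varphi$ is continuous and nonincreasing on $[0,\infty)$.
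\end{proof}

\subsection{Choosing the Order and the Centers}
Assume for now that we know a vector $x\in(0,1]^n$ with
\begin{equation}\label{eq:guess}
\big|\log\big(x_i\,g_{i,n}(U\be_0)\big)\big|\le\theta\qquad\text{for all }i\in[n].
\end{equation}
We remove this assumption at the end. For $I\subseteq[n]$, let $W(I)=\sum_{k\in I}x_k\be_k$.

\begin{lemma}\label{lem:batches}
In polynomial time we can partition $[n]$ into nonempty batches $I_1,\dots,I_B$, with $B=O(\Lambda/\eta)$, such that the centers $c_b=U\be_0+W(I_{b+1}\cup\dots\cup I_B)$ satisfy $W(I_b)\preceq\eta c_b$ for $1\le b\le B$.
\end{lemma}
\begin{proof}
Let $\psi(y)$ be the sum of $e^\rho$ over the $d$ roots $\rho$ of $s\mapsto P(s\be_0-y)$. Then $y\preceq(\log\psi(y))\be_0$. Let $0\preceq v\preceq\be_0$, and let $\xi$ be a Bernoulli variable with mean $1/m$. Take the matrices $Y,V$ of Fact~\ref{fact:hv}. The eigenvalues of $V$ lie in $[0,1]$. By the Golden--Thompson inequality $\tr e^{Y+Y'}\le\tr(e^Ye^{Y'})$,
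\[
\mathbb E\,\psi\big(y+(\xi-2/m)v\big)\le\tr\big(e^Y\,\mathbb E\,e^{(\xi-2/m)V}\big)\le\psi(y).
\]
The last step uses $e^a-1\le2a$ for $a\in[0,1]$.

Given $I\subseteq[n]$, distribute its elements one at a time among sets $J_1,\dots,J_m$. Each time, minimize
\[
\sum_{a=1}^m\psi\Big(W(J_a)-\frac2mW(J_1\cup\dots\cup J_m)\Big).
\]
This potential starts at $md$, and a uniformly random choice does not increase it in expectation. The oracle and univariate root finding let us evaluate it with relative error $1/(10n)$, so it ends below $2md$. Thus every part $J$ has $W(J)\preceq(2/m)W(I)+\log(2md)\be_0$. Rearranging,
\[
W(J)\preceq\frac4mW(I\setminus J)+2\log(2md)\be_0\preceq\eta\big(W(I\setminus J)+U\be_0\big).
\]
Start with $I=[n]$, take the part with the most elements as the next batch, and repeat on the rest. Each round removes at least a $1/m$ fraction of the elements, so $B\le m\log n+1$.
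\end{proof}

Renumber the variables so that $I_1,\dots,I_B$ are consecutive intervals. The next lemma shows that the centers follow the translations of Lemma~\ref{lem:step}.

\begin{lemma}\label{lem:track}
For $k\in I_b$, we have $h_k(c_b)=(1+O(\theta))x_k$.
\end{lemma}
\begin{proof}
Let $G_{i,b}=g_{i,k}$, where $k$ is the last index of $I_b$, and let $G_{i,0}=g_{i,0}$. Define $y_B=U\be_0$ and $y_{b-1}=y_b+\sum_{k\in I_b}h_k(y_b)\be_k$. We prove by downward induction on $b$, for an absolute constant $C_1$, that
\begin{align}
|\log(x_iG_{i,b}(y_b))|&\le\theta+C_1(B-b)\eta^2&&\text{for all }i,\label{eq:t1}\\
|\log(h_k(y_{b'})/x_k)|&\le3\theta&&\text{for all }b'>b\text{ and }k\in I_{b'}.\label{eq:t2}
\end{align}
The case $b=B$ is \eqref{eq:guess}. Since $B\eta^2=O(\Lambda\eta)$, the right side of \eqref{eq:t1} is at most $2\theta$.

Assume both statements for $b$. By \eqref{eq:t2}, we have $c_b\preceq2y_b$, so $W(I_b)\preceq2\eta y_b$. Consider the box
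\[
\mathcal Y=\Big\{y_b+\sum_{k\in I_b}s_k\be_k\ :\ 0\le s_k\le4x_k\Big\}.
\]
By Lemma~\ref{lem:norm}(c,d), each $h_k$ varies on $\mathcal Y$ by a factor $1+O(\eta)$. For $k\in I_b$, the inequality in Lemma~\ref{lem:step} gives $h_k(y_b)\le1/G_{k,b}(y_b)\le e^{2\theta}x_k$. So $h_k\le2x_k$ on $\mathcal Y$.

Fix $i$, and apply Lemma~\ref{lem:step} to the indices of $I_b$ in decreasing order, starting at $y_b$. All points visited lie in $\mathcal Y$. Since $1/U\le\eta$, we obtain
\[
G_{i,b}(y_b)=G_{i,b-1}(y'),\qquad y'=y_b+\sum_{k\in I_b}(1+O(\eta))\,h_k(y_b)\,\be_k.
\]
Lemma~\ref{lem:norm}(c) gives $|y'-y_{b-1}|_{y_{b-1}}=O(\eta^2)$, and part (d) then gives \eqref{eq:t1} for $b-1$. If $i\in I_b$, stop the same process just after index $i$. This gives $G_{i,b}(y_b)=1/h_i(y'')$ for some $y''\in\mathcal Y$. Hence $|\log(h_i(y_b)/x_i)|\le2\theta+O(\eta)\le3\theta$, which completes the induction.

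Finally, \eqref{eq:t2} and Lemma~\ref{lem:norm}(c) give $|y_b-c_b|_{c_b}=O(\theta)$. So $h_k(c_b)=(1+O(\theta))h_k(y_b)$.
\end{proof}

\subsection{Propagation of Errors}
For a function $E$ holomorphic near $c$, let $E^{(l)}(u)$ be the degree $l$ homogeneous part of $E(c+u)$. Let $[E]_c$ be its Taylor polynomial of degree $j$ at $c$, and put
\[
\|E\|_c=\sum_{l\ge0}r^l\sup_{|u|_c\le1}|E^{(l)}(u)|.
\]
For vector-valued functions, we measure the values in $|\cdot|_c$. This norm is submultiplicative, and truncation does not increase it.

If $E$ is homogeneous of degree $l\ge1$, Cauchy's estimate with radius $1/l$ gives $\sup|\partial_wE|\le3l\,|w|_c\sup|E|$ on the unit ball. Consequently, for a polynomial $E$ of degree at most $j$ and a vector field $V$,
\begin{equation}\label{eq:der}
\big\|D^sE[V,\dots,V]\big\|_c\le\big(3j\|V\|_c/r\big)^s\,\|E\|_c.
\end{equation}
Here $D^sE$ is the $s$-th derivative, viewed as a multilinear form. By Taylor's formula, translating $E$ by a vector $w$ multiplies its norm by at most $\exp(3j|w|_c/r)$.

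For $k\in I_b$, define an operator on polynomials of degree at most $j$ by $X_kE=[h_k\partial_kE]_{c_b}$. Then $1+X_k$ is the truncated linearization of \eqref{eq:rec}. In products of these operators, smaller indices act first. Put $\beta=j\eta/r=r^3$.

\begin{lemma}\label{lem:prop}
Let $c=c_b$ and $c'=c_{b-1}$, and let $E$ be a polynomial of degree at most $j$. Then $\|E\|_c\le2\|E\|_{c'}$. The product of the operators $1+X_k$ over any subinterval of $I_b$ has operator norm at most $2$ for $\|\cdot\|_c$. Moreover,
\[
\Big\|\prod_{k\in I_b}(1+X_k)\,E\Big\|_c\le\exp\big(O(j\eta r)\big)\,\|E\|_{c'}.
\]
\end{lemma}
\begin{proof}
Translation by $c'-c=W(I_b)$ maps $\Omega$ into itself, so $|u|_{c'}\le|u|_c$ for all $u$. Also $|c-c'|_{c'}\le2\eta$. Hence $\|E\|_c\le e^{6\beta}\|E\|_{c'}$, which proves the first claim.

\emph{Reduction to first order.} For $|\zeta_k|\le1$, let $V_\zeta(z)=\sum_{k\in I_b}\zeta_kh_k(z)\be_k$. Lemmas~\ref{lem:norm} and~\ref{lem:track} give $|V_\zeta(c+u)|_c=O(\eta)$ for $|u|_c\le1/2$. Thus $\|V_\zeta^{(l)}\|_c=O(\eta(2r)^l)$. By \eqref{eq:der}, every operator $\sum_k\zeta_kX_k$ has norm $O(\beta)$.

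The discrete Fourier expansion of an interval gives, for $k,l\in[n]$,
\[
\bone[k>l]=\sum_{\zeta^{2n}=1}a_\zeta\,\zeta^{k-l},\qquad\sum_\zeta|a_\zeta|=O(\Lambda).
\]
Using this for each adjacent pair of indices, the sum $\sum_{k_1>\dots>k_s}X_{k_1}\cdots X_{k_s}$ over any subinterval of $I_b$ has norm at most $O(\Lambda)^{s-1}O(\beta)^s$. Since $\Lambda\beta$ is small, the second claim follows, and
\[
\prod_{k\in I_b}(1+X_k)=1+\sum_{k\in I_b}X_k+O(\Lambda\beta^2).
\]

\emph{Reduction to a substitution.} Let $V=\sum_{k\in I_b}h_k\be_k$ and $\Phi(z)=z+V(z)$, so that $\sum_kX_kE=[DE[V]]_c$. By \eqref{eq:der}, the terms of $V$ of degree at least two contribute $O(j\eta r)\|E\|_c$. For the affine part of $V$, use Taylor's formula and \eqref{eq:der} with $s\ge2$. We find that $\prod_k(1+X_k)E$ differs from the polynomial
\[
E^*(c+u)=E\big(\Phi(c)+D\Phi(c)u\big)
\]
by at most $O(j\eta r+\Lambda\beta^2)\|E\|_c$ in norm.

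\emph{The substitution is nearly a contraction.} Since $\re h_k>0$, the map $\Phi$ sends $\Omega$ into itself. Let $w=\Phi(c)-c'=\sum_{k\in I_b}(h_k(c)-x_k)\be_k$. By Lemma~\ref{lem:track}, we have $|w|_{c'}=O(\theta\eta)$, and $w\preceq\mu\Phi(c)$ for some $0<\mu=O(\theta\eta)$. Therefore
\[
z\mapsto(1-\mu)\Phi(z)+\mu\Phi(c)-w
\]
maps $\Omega$ into itself and sends $c$ to $c'$. Lemma~\ref{lem:norm}(a) gives $|D\Phi(c)u|_{c'}\le|u|_c/(1-\mu)$. Hence
\[
\|E^*\|_c\le(1-\mu)^{-j}\exp(3j|w|_{c'}/r)\,\|E\|_{c'}=e^{O(\theta\beta)}\|E\|_{c'}.
\]
The lemma follows because $\theta\beta=j\eta r=r^5$ and $\Lambda\beta^2\le r^5$.
\end{proof}

\subsection{The Algorithm}
\begin{proof}[Proof of Proposition~\ref{prop:stable}]
Given $x$ satisfying \eqref{eq:guess}, compute the batches and centers of Lemma~\ref{lem:batches}. Initialize $\tilde F=[\log P]_{c_0}$. Each derivative of $P$ of order at most $j$ can be found by interpolation from $(d+1)^j$ evaluations. For $b=1,\dots,B$, re-expand $\tilde F$ about $c_b$. Then, for each $k\in I_b$ in order, update
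\[
\tilde F\leftarrow\big[\tilde F+\log(1+\partial_k\tilde F)\big]_{c_b}.
\]

Let $\eps_0=d(3r)^j$. After each operation, round the coefficients with error at most $\eps_0$ in the current norm. Polynomially many bits suffice for this. Indeed, the linear forms $y_0$ and $y_0+\tau y_i$ divide $P$, so they are positive on $K$. It follows that $\|u\|_\infty\le O(U/\tau)|u|_{c_b}$ at every center. One pass therefore takes time $d^{O(j)}$.

Let $E=\tilde F-[F_k]_c$, where $k$ and $c$ are the current index and center. For $|u|_c\le1$, the polynomial $s\mapsto P_k(c+su)$ has degree at most $d$ and no roots in the open unit disc. So $|F_k^{(l)}(u)|\le d$ for all $l\ge1$. There are two kinds of operation to consider.
\begin{itemize}
\item A change of center from $c'$ to $c$ adds $-\big[F_k-[F_k]_{c'}\big]_c$ to $E$. For $|u|_c\le2r$ we have $|c+u-c'|_{c'}\le3r$, so $F_k-[F_k]_{c'}$ has absolute value at most $\eps_0$ at $c+u$. By Cauchy's estimate, the added term has norm at most $2\eps_0$.
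\item For the update at index $k$, let $\sigma=\partial_kF_{k-1}^{(j+1)}$. Since $|\be_k|_c\le2/U$, we have $\|\sigma\|_c\le\eps_0$. Also $1+\partial_k\tilde F=[1/h_k]_c+\partial_kE-\sigma$, and $\|h_k\|_c\le2$. So the new error is
\[
E+\big[\log(1+h_k\partial_kE-h_k\sigma)\big]_c=(1+X_k)E+O(\eps_0+\|E\|_c^2),
\]
as long as $\|E\|_c\le\sqrt{\eps_0}$. In particular, the logarithm in the update is defined.
\end{itemize}

As long as $\|E\|_c\le\sqrt{\eps_0}$, each of the $O(n)$ operations thus introduces a new error $O(\eps_0)$. By Lemma~\ref{lem:prop}, the later operations together amplify it by at most
\[
O(1)\cdot\exp\big(O(Bj\eta r)\big)=O(1)\cdot e^{O(\kappa j)}=O(2^j).
\]
So $\|E\|_c=O(n2^j\eps_0)$. Recall that $nd\le e^j$ and $j\ge3$. For small $\kappa$, this bound is below both $\sqrt{\eps_0}$ and $\theta2^{-j}$. By induction, it holds throughout the pass.

At the end, $\tilde F(U\be_0)$ is within $\theta2^{-j}$ of $F_n(U\be_0)$. Together with the initial change to $p$, this gives the claimed accuracy. Moreover, each $1+\partial_i\tilde F(U\be_0)$ is within $\theta/8$ of $g_{i,n}(U\be_0)\ge1$. So the pass also returns a vector in $(0,1]^n$ that satisfies \eqref{eq:guess} with $\theta/2$ in place of $\theta$.

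It remains to obtain the first vector $x$. For $U'\ge U$, the roots of $s\mapsto P_n(U'\be_0+s\be_i)$ are at most $-U'$, so $1\le g_{i,n}(U'\be_0)\le1+d/U'$. Thus $x=\bone$ satisfies \eqref{eq:guess} at $U'=\max\{U,d/\theta\}$. By Lemma~\ref{lem:norm}(c,d), lowering $U'$ by a fraction of at most $\theta/12$ changes each $\log g_{i,n}(U'\be_0)$ by at most $\theta/2$. So the vector returned by one pass is a valid input for the next. We reach $U$ after $O(\theta^{-1}\log(d/\theta))$ passes.
\end{proof}

\end{document}
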